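\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\def\H{\mathcal{H}}
\def\F{\mathcal{F}}
\def\I{\mathcal{I}}
\def\U{\mathcal{U}}
\newcommand{\Tr}{\mathrm{Tr}\,}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\rank}{\mathrm{rank}\,}
\newcommand{\ea}{\mathrm{ea}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}

\title{Strong converse and reverse Shannon theorems for energy-constrained quantum channels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider an arbitrary quantum channel whose input Hamiltonian $G$ has a finite partition
function at all temperatures, for example any channel acting on finitely many bosonic modes.
We prove an exponential strong converse for its energy-constrained classical, private, quantum
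and entanglement-assisted capacities, for codes whose total energy is confined to $[0,nE]$.
For the quantum capacity this was open even for the pure-loss channel. The condition on $G$
cannot be weakened.

We obtain the quantum reverse Shannon theorem in the same generality, with exponentially small
error.

If only the mean energy is bounded by $nE$, we find the exact dependence on the permitted error
$\varepsilon$. Each capacity takes its value at energy $E/(1-\varepsilon)$, and the simulation
cost is the entanglement-assisted capacity at energy $E/\varepsilon$. The proofs are based on
approximating the Stinespring isometry in Shirokov's operator \emph{E}-norm.
\end{abstract}

\tableofcontents

\section{Introduction}

A capacity of a quantum channel is the largest rate of transmission with vanishing error. Two
kinds of results give this number a stronger meaning. A \emph{strong converse} says that above
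the capacity the fidelity of every code tends to zero. The \emph{reverse Shannon theorem} says
that shared entanglement and classical communication at the entanglement-assisted capacity
suffice to simulate the channel.

In finite dimensions the reverse Shannon theorem is due to Bennett et al.\ \cite{BDHSW} and to
Berta, Christandl and Renner \cite{BCR}. It implies the strong converse for the
entanglement-assisted capacity (see also \cite{GW}). Exponential strong converses without
assistance were obtained in 2026, for degradable and antidegradable channels in \cite{KBK} and
for the classical and quantum capacities of all finite-dimensional channels in \cite{CT} (see
also \cite{BT}).

Optical channels have infinite-dimensional inputs, and their capacities are studied under an
energy constraint \cite{Hol,HS,WQ}. If only the mean energy is bounded, the strong converse
fails, since the sender can use a more energetic code part of the time \cite{WW}. One therefore
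asks that the input of $n$ channel uses lie, up to a small probability, in the subspace of total
energy at most $nE$. In this form the strong converse is known for the classical capacity of
phase-insensitive Gaussian channels \cite{WW,BGWW}. Pirandola \cite{Pir} has recently proved it
at the two-way assisted capacity of the pure-loss channel, for parallel protocols. Wilde
\cite{Wil} has proved the strong converse for the \emph{unconstrained} quantum capacity of the
pure-loss channel, and notes that his result does not reach the smaller threshold at finite
energy. We know of no general result, and of no reverse Shannon theorem, for energy-constrained
channels with infinite-dimensional input.

In this article we settle these questions for all channels, assuming only that the input
Hamiltonian $G$ satisfies
\begin{equation}\label{gibbs}
\Tr e^{-sG}<+\infty\quad\text{for all } s>0 .
\end{equation}
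No condition is imposed on the output or on the environment.

The operator \emph{E}-norms of Shirokov \cite{Sh} are what makes this possible. A Stinespring
isometry with infinite-dimensional input cannot be approximated in the operator norm by operators
of finite rank, but it can be in the \emph{E}-norm. It is also shown in \cite{Sh} that a bound
on the \emph{E}-norm is equivalent to an operator inequality linear in $G$. Such an inequality
can be raised to a tensor power. In Section 3 we use it to show that on inputs of energy at most
$nE$ all but a small fraction of the output--environment pairs lie in a fixed finite-dimensional
product subspace, up to an exponentially small error.

The next step follows a plan from the finite-dimensional theory. One turns a code of small
fidelity into an input with large information content, by approximating the projector onto the
range of the Stinespring isometry by a polynomial of low degree. We owe this plan to the quantum
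blowing-up argument of Beigi and Tomamichel \cite{BT}, and to the polynomial method in
\cite{KBK}.\footnote{The results of \cite{KBK,CT} are described in \cite{Wil}. Our account of the
method of \cite{KBK}, and our reference to \cite{BT}, are from memory. No result of these three
papers is used in the proofs.} Its exponent deteriorates with the dimension. It therefore cannot
simply be applied after truncating the input, which produces a coherent sum over exponentially
many sets of truncated sites. Our main technical result, Proposition \ref{approx}, removes this
obstacle by cutting at the output, where these sets give mutually orthogonal subspaces.

The strong converse theorem is proved in Section 4, where we also show that condition
(\ref{gibbs}) is necessary. Section 5 contains the reverse Shannon theorem and the
entanglement-assisted case of the strong converse. In Section 6 we determine the capacities and
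the simulation cost at a fixed error under the mean energy constraint. The pure-loss channel is
considered there as an example.

\section{Preliminaries}

All Hilbert spaces are separable, logarithms are natural, and identity factors are often omitted.
For a vector $\xi$ of a composite system, $\xi_X$ denotes the marginal of
$|\xi\rangle\langle\xi|$ on a subsystem $X$. The fidelity of positive trace class operators is
$F(\rho,\sigma)=\|\sqrt{\rho}\sqrt{\sigma}\|_1^2$.

We fix a channel $\Phi$ from $A$ to $B$ with a Stinespring isometry
$V:\H_A\to\H_{BZ}=\H_B\otimes\H_Z$, and put $V_n=V^{\otimes n}$. The Hamiltonian $G\geq0$ on
$\H_A$ satisfies (\ref{gibbs}), so it has discrete spectrum of finite multiplicity. Its least
eigenvalue is taken to be $0$. We write $G_n$ for the sum of $n$ copies of $G$ on
$\H_A^{\otimes n}$, and $P_n^E$ for the spectral projector of $G_n$ on $[0,nE]$.

The operator \emph{E}-norm of a bounded operator $X$ defined on $\H_A$ is
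$$
\|X\|_E^G=\sup\{\|X\varphi\|\;|\;\|\varphi\|=1,\ \langle\varphi|G|\varphi\rangle\leq E\},
\qquad E>0 .
$$
We need two of its properties.\footnote{In \cite{Sh} the space $\H_A$ is infinite-dimensional. If
$\dim\H_A<+\infty$, all the arguments below work with the operator norm and $b=0$.}

\begin{lemma}[{\cite[Theorem 3B, Proposition 2B, Remark 1]{Sh}}]\label{enorm}
{\rm A)} $[\|X\|_E^G]^2$ is the infimum of $a+bE$ over all $a,b\geq0$ such that
$X^*X\leq aI+bG$ as quadratic forms.

{\rm B)} If a bounded sequence $X_k$ tends to zero strongly, then $\|X_k\|_E^G\to0$.
\end{lemma}

We also use Uhlmann's theorem in the following standard form.

\begin{lemma}\label{uhl}
Let $v\in\H_X\otimes\H_{X'}$. A vector $u\in\H_X\otimes\H_{X''}$ satisfies $u_X\leq v_X$ if and
only if $u=(I\otimes w)v$ for a contraction $w:\H_{X'}\to\H_{X''}$. For any
$\zeta\in\H_X\otimes\H_{X''}$ the maximum of $|\langle u|\zeta\rangle|$ over these $u$ is
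$\sqrt{F(\zeta_X,v_X)}$.
\end{lemma}

Let $D(\cdot\|\cdot)$ be the relative entropy. If $R$ is a system of finite dimension $M$ and
$\pi=I_R/M$, then for a state $\xi$ we put
$$
H(R|Y)=\ln M-D(\xi_{RY}\|\pi\otimes\xi_Y),\qquad I(R\!:\!Y)=H(R)-H(R|Y).
$$
These quantities are continuous in the trace norm for any $Y$, by the Alicki--Fannes inequality
\cite{Win}. Hence the usual identities hold for infinite-dimensional $Y$. In particular,
$H(R|Y)=-H(R|Y')$ for a pure state of $RYY'$, and
\begin{equation}\label{chain}
D(\xi_{RY}\|\omega\otimes\xi_Y)=I(R\!:\!Y)+D(\xi_R\|\omega)
\end{equation}
for any state $\omega$ of $R$.

\subsection{Codes and capacities}

We treat four tasks $x\in\{\mathrm c,\mathrm p,\mathrm q,\ea\}$. A code of length $n$ and size
$M$, and its fidelity $\F$, are defined as follows.
\begin{itemize}
\item[(c)] States $\rho_1,\dots,\rho_M$ of $A^n$ and a POVM $\{\Lambda_m\}$ on $B^n$. Here $\F$
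is the average probability of correct decoding.
\item[(p)] The same data, with
$$
\sqrt{\F}=\sup_\sigma\frac1M\sum_m
\sqrt{F\bigl(\mathrm{Tr}_{B^n}\Lambda_mV_n\rho_mV_n^*,\,\sigma\bigr)},
$$
where $\sigma$ runs over the states of $Z^n$. This is the fidelity of the joint state of the
message, its estimate and the environment with an ideal secret key.
\item[(q)] A state of $RA^n$, $\dim\H_R=M$, and a decoding channel $\mathcal D$ from $B^n$ to a
copy of $R$. Here $\F$ is the fidelity of the result with a maximally entangled vector $\Omega_M$.
\item[(ea)] States $\rho_m$ of $A^nB'$ with a common marginal on $B'$, and a POVM $\{\Lambda_m\}$
on $B^nB'$. Here $\F$ is the average probability of correct decoding.
\end{itemize}
In each case $\bar\rho$ denotes the state of $A^n$, averaged over the messages.

For a state $\rho$ of $RA^n$ with $\dim\H_R<+\infty$ define, in the state $V_n\rho V_n^*$,
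$$
\I_{\mathrm c}=\I_{\ea}=I(R\!:\!B^n),\qquad
\I_{\mathrm p}=I(R\!:\!B^n)-I(R\!:\!Z^n),\qquad
\I_{\mathrm q}=-H(R|B^n).
$$
For $x=\mathrm c,\mathrm p$ the system $R$ is required to be classical. The energy-constrained
capacities are given by the usual regularized expressions
\begin{equation}\label{cap}
C_x(E)=\sup\{n^{-1}\I_x(\rho)\;|\;n\geq1,\ \Tr G_n\rho_{A^n}\leq nE\}.
\end{equation}
For $x=\ea$ it suffices to take $n=1$ \cite{HS}. We have
$\I_x\leq2H(\rho_{A^n})\leq2n(E+\ln\Tr e^{-G})$, and $\I_x$ is additive on product inputs. So
$C_x$ is finite, nondecreasing and concave. In particular, it is continuous on $(0,+\infty)$.

The next lemma is the direct coding theorem. We derive the form we need from the following known
statement (\cite{Hol} for $x=\mathrm c,\ea$ and \cite{WQ} for $x=\mathrm p,\mathrm q$). For a
finite-dimensional channel and a one-letter input $\rho$ of mean energy less than $E_0$, every
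rate below $\I_x(\rho)$ is achieved by codes with $\F\to1$ and mean energy at most $E_0$ per
use.\footnote{For $x=\mathrm q,\ea$ it is stated for pure $\rho$. Mixed states are covered by
convexity and time sharing for $x=\mathrm q$, and by purification for $x=\ea$.}

\begin{lemma}\label{direct}
If $r<C_x(E)$, there is a sequence of codes of lengths $n=1,2,\dots$ and sizes at least $e^{nr}$
such that $\F\to1$ and $\Tr P_n^E\bar\rho=1$.
\end{lemma}

\begin{proof}
By continuity of $C_x$ there are $E_0<E$, a number $k$ and a state $\rho$ of $RA^k$ with
$\Tr G_k\rho_{A^k}<kE_0$ and $\I_x(\rho)>kr$. For a projector $P$ and a unit vector $e$ in its
range, consider the channel
$$
\mathcal T_{P}(\sigma)=P\sigma P+[\Tr(I-P)\sigma]\,|e\rangle\langle e| .
$$
It has the Stinespring isometry $\varphi\mapsto P\varphi\otimes e_0+e\otimes(I-P)\varphi$, with
environment $\mathbb Ce_0\oplus\H$. As $P\uparrow I$, this isometry tends strongly to
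$\varphi\mapsto\varphi\otimes e_0$.

Apply such a channel to $\rho$, with a spectral projector of $G_k$ and a ground state $e$. Apply
another one, with $P$ of finite rank, after $\Phi^{\otimes k}$. The energy does not increase, and
$\I_x>kr$ still holds if the projectors are large enough. We obtain a finite-dimensional channel
whose codes are codes for $\Phi^{\otimes k}$ with at least the same fidelity. Hence there are
codes for $\Phi$ of a fixed rate greater than $r$, with $\F\to1$ and mean energy at most $E_0$
per use, whose energy per use is a uniformly bounded random variable.

Take the product of $\ell$ copies of such a code, where $\ell\to\infty$ sufficiently slowly with
$n$, and fill the $o(n)$ remaining inputs with ground states. Then still $\F\to1$, and
$1-\Tr P_n^E\bar\rho=O(1/\ell)$ by Chebyshev's inequality. Finally apply $\mathcal T_{P_n^E}$ to
$A^n$. This changes the joint state of the code by $o(1)$ in the trace norm.
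\end{proof}

\section{Operator \emph{E}-norms and tensor powers of a Stinespring isometry}

\subsection{A large deviation estimate}

For a projector $Q$ on $\H_{BZ}$ and a set $S\subseteq\{1,\dots,n\}$ put
$$
Q_S=(I-Q)^{\otimes S}\otimes Q^{\otimes S^c}.
$$
These projectors are mutually orthogonal and their sum is $I$. The \emph{E}-norm of the single
operator $(I-Q)V$ controls the contribution of large sets $S$ for all $n$.

\begin{proposition}\label{tail}
For any $\delta>0$ and any $n$,
$$
\Bigl\|\sum_{|S|>\delta n}Q_SV_nP_n^E\Bigr\|^2\leq
\exp\Bigl(-n\delta+2n\bigl[\|(I-Q)V\|_E^G\bigr]^2\Bigr).
$$
\end{proposition}

\begin{proof}
Let $a,b\geq0$ be such that $V^*(I-Q)V\leq aI+bG$. Tensor products preserve the order of positive
operators. So, as quadratic forms on the range of $P_n^E$,
\begin{align*}
V_n^*\Bigl(\sum_Se^{|S|}Q_S\Bigr)V_n&=\bigl(I+(e-1)V^*(I-Q)V\bigr)^{\otimes n}\\
&\leq\bigl((1+2a)I+2bG\bigr)^{\otimes n}\leq e^{2an+2bG_n}\leq e^{2n(a+bE)}I .
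\end{align*}
It remains to apply Markov's inequality and Lemma \ref{enorm}A.
\end{proof}

\subsection{Approximation by operators of small weight}

\begin{definition}
An operator on $\H_{BZ}^{\otimes n}$ is \emph{elementary} if it has the form
$$
|\phi\rangle\langle\phi'|\otimes X_B\otimes X_Z,
$$
where, for some set $S$ of sites, $\phi$ and $\phi'$ are unit vectors in $\H_{BZ}^{\otimes S}$,
while $X_B$ and $X_Z$ are contractions on $\H_B^{\otimes S^c}$ and $\H_Z^{\otimes S^c}$. An
operator has \emph{weight at most} $t$ if it is a finite linear combination of elementary
operators whose coefficients have absolute sum at most $t$.
\end{definition}

The vectors $\phi$ and $\phi'$ may be arbitrarily entangled between the output and the
environment. This is why the dimensions of $B$ and $Z$ will play no role.

The following lemma is a version of the approximation of the AND function with exponentially
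small error \cite{BCWZ}. We give a short analytic proof.

\begin{lemma}\label{poly}
For any $\eta>0$ and $\epsilon\in(0,1)$ there are $c>0$ and complex numbers $\alpha_{n,j}$,
$|\alpha_{n,j}|\leq e^{\eta n}\epsilon^j$, such that for all $n$ and all operators
$0\leq\Delta\leq I$,
$$
\Bigl\|\Delta^{\otimes n}-\sum_{J\subseteq\{1,\dots,n\}}\alpha_{n,|J|}\,
\Delta^{\otimes J}\otimes I^{\otimes J^c}\Bigr\|\leq e^{-cn}.
$$
\end{lemma}

\begin{proof}
Let $\Gamma$ be the arc of the unit circle on which $|1-z|\leq\epsilon$, and let
$h(z)=(1+tz)/(1-tz)$ with $t\in(0,1)$. On the circle $\mathrm{Re}\,h$ is the Poisson kernel. It
is at most $2/(1-t)$, and for $t$ close to $1$ it is at most $1/2$ outside $\Gamma$. Fix such a
$t$, and put $c=\eta(1-t)/4$ and $\gamma=e^{2c(h-1)}$. Then $\gamma(0)=1$, $|\gamma|\leq e^\eta$
on $\Gamma$, and $|\gamma|\leq e^{-c}$ on the rest of the circle.

The operator $\Delta_z=zI+(1-z)\Delta$ is a contraction for $|z|=1$. By the mean value property,
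$$
\Delta^{\otimes n}=\int_{|z|=1}\gamma(z)^n\Delta_z^{\otimes n}\,\frac{|dz|}{2\pi}.
$$
The integral over the complement of $\Gamma$ has norm at most $e^{-cn}$. Expanding the tensor
power in the integral over $\Gamma$ gives the assertion with
$\alpha_{n,j}=\int_\Gamma\gamma(z)^nz^{n-j}(1-z)^j\,|dz|/2\pi$.
\end{proof}

\begin{proposition}\label{approx}
For any $E>0$ and $\eta\in(0,1)$ there are $c_1>0$ and projectors $\Pi_n$ on
$\H_{BZ}^{\otimes n}$ with the following properties for all $n$.

{\rm A)} $\|(I-\Pi_n)V_nP_n^E\|\leq e^{-c_1n}$.

{\rm B)} For every operator $0\leq\Delta\leq I$ on $\H_{BZ}$ there is an operator $T$ of weight
at most $e^{\eta n}$ such that $\|\Delta^{\otimes n}\Pi_n-T\|\leq e^{-c_1n}$.
\end{proposition}

It is essential that $c_1$ does not depend on $\Delta$, which may have infinite rank.

\begin{proof}
Let $\mathcal L_S\subset\H_A^{\otimes S}$ be the subspace on which the total energy of the sites
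in $S$ is at most $nE$. With $s_0=\eta/(4E)$ we have
$\dim\mathcal L_S\leq e^{\eta n/4}(\Tr e^{-s_0G})^{|S|}$, and the trace is finite by
(\ref{gibbs}). For $\delta\leq1/2$ there are at most $e^{nh_2(\delta)}$ sets with
$|S|\leq\delta n$, where $h_2$ is the binary entropy. So we can fix $\delta>0$ such that
\begin{equation}\label{count}
\sum_{|S|\leq\delta n}\dim\mathcal L_S\leq e^{\eta n/2}\quad\text{for all } n .
\end{equation}
By Lemma \ref{enorm}B there is a product projector $Q=Q_B\otimes Q_Z$ of finite rank $d\geq1$
such that $[\|(I-Q)V\|_E^G]^2\leq\delta/4$. Let $\Pi^S$ be the projector onto
$((I-Q)V)^{\otimes S}\mathcal L_S$, and put
$$
\Pi_n=\sum_{|S|\leq\delta n}\Pi^S\otimes Q^{\otimes S^c}.
$$
The summand with index $S$ is a subprojector of $Q_S$. Hence $\Pi_n$ is a projector.

A) The range of $P_n^E$ is contained in $\mathcal L_S\otimes\H_A^{\otimes S^c}$ for every $S$.
So $\Pi_n$ acts as the identity on the range of $Q_SV_nP_n^E$ if $|S|\leq\delta n$, and it
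annihilates this range otherwise. By Proposition \ref{tail},
$$
\|(I-\Pi_n)V_nP_n^E\|=\Bigl\|\sum_{|S|>\delta n}Q_SV_nP_n^E\Bigr\|\leq e^{-\delta n/4}.
$$

B) Apply Lemma \ref{poly} with the parameters $\eta/4$ and $\epsilon=\eta/(4d)$, and put
$$
T=\sum_J\alpha_{n,|J|}\,(\Delta^{\otimes J}\otimes I^{\otimes J^c})\,\Pi_n .
$$
Then $\|\Delta^{\otimes n}\Pi_n-T\|\leq e^{-cn}$, where $c$ does not depend on $\Delta$. The
operator $(\Delta^{\otimes J}\otimes I^{\otimes J^c})(\Pi^S\otimes Q^{\otimes S^c})$ equals
$X\otimes Q^{\otimes(S\cup J)^c}$, where $X$ is a contraction on the sites $S\cup J$ of rank at
most $d^{|J|}\dim\mathcal L_S$. Since $Q=Q_B\otimes Q_Z$, the singular value decomposition of $X$
shows that this operator has weight at most $d^{|J|}\dim\mathcal L_S$. By (\ref{count}), $T$ has
weight at most
$$
e^{\eta n/4}(1+\epsilon d)^ne^{\eta n/2}\leq e^{\eta n}.
$$
So both parts hold with $c_1=\min\{c,\delta/4\}$.
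\end{proof}

\subsection{From test vectors to input states}

Let $R$ be a finite-dimensional system and $K$ an arbitrary auxiliary system. Let $Y$ be either
$B^n$ or $B^nK$. For a state $\omega$ of $R$ denote by $\U_\omega^Y$ the set of vectors $u$ of
$RB^nZ^nK$ such that $u_{RY}\leq\omega\otimes\sigma$ for some state $\sigma$ of $Y$. Consider the
seminorm
$$
f_\omega^Y(\zeta)=\sup\{|\langle u|\zeta\rangle|\;|\;u\in\U_\omega^Y\}
=\sup_\sigma\sqrt{F(\zeta_{RY},\omega\otimes\sigma)},
$$
where the second equality follows from Lemma \ref{uhl}.

\begin{lemma}\label{semi}
If $T$ has weight at most $t$, then $f_\omega^Y(T\zeta)\leq t\,f_\omega^Y(\zeta)$.
\end{lemma}

\begin{proof}
The adjoint of an elementary operator is elementary. So it suffices to show that
$T=|\phi\rangle\langle\phi'|\otimes X_B\otimes X_Z$ maps $\U_\omega^Y$ into itself. Write
$Y=B^SY'$, where $B^S$ consists of the outputs in $S$. Let $u_{RY}\leq\omega\otimes\sigma$ and
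$u'=(\langle\phi'|\otimes X_Z)u$. The operator $\langle\phi'|\otimes X_Z$ is a contraction that
does not act on $RY'$, so $u'_{RY'}\leq u_{RY'}\leq\omega\otimes\sigma_{Y'}$. Hence
$$
(Tu)_{RY}=\phi_{B^S}\otimes X_Bu'_{RY'}X_B^*\leq
\omega\otimes\phi_{B^S}\otimes X_B\sigma_{Y'}X_B^*,
$$
and the operator multiplying $\omega$ has trace at most $1$.
\end{proof}

The next proposition is the form in which the above results will be applied. The test vector
$\tau$ in it need not lie in the range of $V_n$.

\begin{proposition}\label{key}
Let $E'>E>0$ and $\eta\in(0,1)$. There are $c\in(0,\eta]$, a number $n_0$ and contractions
$L_n:\H_{BZ}^{\otimes n}\to\H_A^{\otimes n}$ with the following properties. Let $n\geq n_0$, let
$R$ and $K$ be as above, and let $\tau$ be a vector of $RB^nZ^nK$ such that
\begin{equation}\label{overlap}
\|\tau\|\leq1,\qquad\|P_n^EV_n^*\tau\|\geq e^{-cn}.
\end{equation}
Then $L_n\tau\neq0$. Put $\chi=L_n\tau/\|L_n\tau\|$ and $\xi=V_n\chi$.

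{\rm A)} $\langle\chi|G_n|\chi\rangle\leq nE'$ and $\xi_R\leq e^{2\eta n}\tau_R$.

{\rm B)} If $[f_\omega^Y(\tau)]^2\leq1/\lambda$ for some $\omega$, $Y$ and $\lambda\geq1$, then
$$
D(\xi_{RY}\|\omega\otimes\xi_Y)\geq(1-\eta)\ln\lambda-5\eta n .
$$
\end{proposition}

\begin{proof}
Take $c_1$ and $\Pi_n$ from Proposition \ref{approx}. Choose $s>0$ such that
$sE'\leq\min\{\eta,c_1/2\}$, and put
$$
c=s(E'-E)/2,\qquad L_n=e^{-sG_n}V_n^*\Pi_n .
$$

A) Let $\varphi=V_n^*\Pi_n\tau$. Since $c\leq c_1/4$, Proposition \ref{approx}A gives
$\|P_n^E\varphi\|\geq e^{-cn}-e^{-c_1n}\geq e^{-2cn}$ for large $n$. Therefore
\begin{equation}\label{low}
\|L_n\tau\|\geq e^{-snE-2cn}=e^{-snE'}\geq\max\{e^{-\eta n},e^{-c_1n/2}\}.
\end{equation}
The contraction $L_n$ does not act on $R$, so $\xi_R\leq e^{2\eta n}\tau_R$. By Jensen's
inequality,
$$
e^{2s\langle\chi|G_n|\chi\rangle}\leq\|e^{sG_n}\chi\|^2
=\|\varphi\|^2/\|L_n\tau\|^2\leq e^{2snE'} .
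$$

B) We have $V_nL_n=\Delta^{\otimes n}\Pi_n$ with $\Delta=Ve^{-sG}V^*$. Take $T$ from Proposition
\ref{approx}B and put $\zeta=T\tau/\|L_n\tau\|$. By (\ref{low}) and Lemma \ref{semi},
$$
\|\xi-\zeta\|\leq e^{-c_1n/2},\qquad
f_\omega^Y(\zeta)\leq\nu,\quad\text{where }\nu=e^{2\eta n}\lambda^{-1/2}.
$$
Let $\sigma=\omega\otimes\xi_Y$ and $\mu=(\eta/4\nu)^2$. Let $\Theta$ be the projector onto the
positive part of $\zeta_{RY}-\mu\sigma$. The Powers--St\o rmer inequality
$\Tr(\sqrt X-\sqrt{X'})^2\leq\|X-X'\|_1$ gives
\begin{align*}
\Tr(I-\Theta)\zeta_{RY}+\mu\,\Tr\Theta\sigma
&=\tfrac12\bigl(\Tr\zeta_{RY}+\mu-\|\zeta_{RY}-\mu\sigma\|_1\bigr)\\
&\leq\sqrt{\mu F(\zeta_{RY},\sigma)}\leq\eta/4 .
\end{align*}
Thus $\Tr\Theta\sigma\leq4\nu^2/\eta$. Also
$\|(I-\Theta)\xi\|\leq\sqrt\eta/2+e^{-c_1n/2}\leq\sqrt\eta$ for large $n$, so that
$\Tr\Theta\xi_{RY}\geq1-\eta$. By monotonicity of the relative entropy under the measurement
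$\{\Theta,I-\Theta\}$,
$$
D(\xi_{RY}\|\sigma)\geq(1-\eta)\ln\frac1{\Tr\Theta\sigma}-\ln2
\geq(1-\eta)\ln\lambda-4\eta n-\ln\frac8\eta .
$$
The last term is at least $-\eta n$ for large $n$. None of the lower bounds on $n$ used above
depends on $R$, $K$, $\tau$, $\omega$ or $\lambda$.
\end{proof}

\section{The strong converse theorem}

By Lemma \ref{direct}, every rate below $C_x(E)$ is achieved by codes supported by $P_n^E$. Above
$C_x(E)$, essentially all the fidelity of a code must come from its part of higher energy.

\begin{theorem}\label{sc}
Let $\Phi$ be any channel, let $G$ satisfy (\ref{gibbs}), and let
$x\in\{\mathrm c,\mathrm p,\mathrm q,\ea\}$ and $E>0$. For every $r>C_x(E)$ there is $c>0$ such
that, for all large $n$, every code of length $n$ and size $M\geq e^{nr}$ satisfies
\begin{equation}\label{main}
\sqrt{\F}\leq e^{-cn}+\sqrt{1-\Tr P_n^E\bar\rho}\,.
\end{equation}
In particular, $\F\to0$ if $\Tr P_n^E\bar\rho\to1$, and $\F\leq e^{-2cn}$ if
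$\Tr P_n^E\bar\rho=1$.
\end{theorem}

\begin{proof}
Here we treat $x=\mathrm q,\mathrm c,\mathrm p$. The case $x=\ea$ is proved in Section 5. By
continuity of $C_x$ we can choose $E'>E$ and $\eta\in(0,1/3)$ such that
\begin{equation}\label{choice}
(1-3\eta)r-10\eta>C_x(E').
\end{equation}
Take $c$ and $n_0$ from Proposition \ref{key}, and suppose that a code of length $n\geq n_0$
violates (\ref{main}).

In each case we will give a unit vector $\psi$ of $RA^nK$, with $\dim\H_R=M$ and
$\psi_{A^n}=\bar\rho$, and a vector $\tau$, $\|\tau\|\leq1$, such that
$\langle\tau|V_n\psi\rangle$ exceeds the right hand side of (\ref{main}). Since
$$
|\langle\tau|V_n\psi\rangle|\leq\|P_n^EV_n^*\tau\|+\|(I-P_n^E)\psi\|,
$$
condition (\ref{overlap}) then holds. Proposition \ref{key} produces an input $\chi$ of mean
energy at most $nE'$ and its output $\xi$. We will show that
\begin{equation}\label{goal}
\I_x(\chi_{RA^n})\geq(1-3\eta)\ln M-10\eta n,
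\end{equation}
which contradicts (\ref{cap}) and (\ref{choice}). Below $\pi=I_R/M$.

\smallskip
\emph{Quantum codes.} Let $\psi$ be a purification of the code state. Put
$$
\Lambda=(\id_R\otimes\mathcal D^*)(|\Omega_M\rangle\langle\Omega_M|),\qquad
\tau=\Lambda V_n\psi/\sqrt{\F}.
$$
We have $0\leq\Lambda\leq I$ and $\|\sqrt\Lambda V_n\psi\|^2=\F$. Hence $\|\tau\|\leq1$,
$\langle\tau|V_n\psi\rangle=\sqrt{\F}$, and $|\langle u|\tau\rangle|\leq\|\sqrt\Lambda u\|$ for
any $u$. Since $\Tr\Lambda(\pi\otimes\sigma)=M^{-2}$ for every state $\sigma$, we get
$[f_\pi^{B^n}(\tau)]^2\leq M^{-2}$. Proposition \ref{key}B gives
$$
\ln M-H(R|B^n)_\xi\geq2(1-\eta)\ln M-5\eta n,
$$
and (\ref{goal}) follows.

\smallskip
\emph{Classical codes.} Let $K=R'K'$, where $R'$ is a copy of $R$, and let $\psi_m$ be a
purification of $\rho_m$ in $A^nK'$. Put
\begin{equation}\label{cl}
\psi=\frac1{\sqrt M}\sum_m|m\rangle_R|m\rangle_{R'}\otimes\psi_m,\qquad
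\Lambda=\sum_m|m\rangle\langle m|_R\otimes\Lambda_m,
\end{equation}
and $\tau=\Lambda V_n\psi/\sqrt{\F}$. Now $\Tr\Lambda(\pi\otimes\sigma)=M^{-1}$, so the same
argument gives $[f_\pi^{B^n}(\tau)]^2\leq M^{-1}$. The vector $\chi$ has the form
$\sum_m|m\rangle_R|m\rangle_{R'}\otimes\chi_m$, so $R$ is classical in the state $\chi_{RA^n}$.

We have $\tau_R\leq\pi/\F\leq e^{2\eta n}\pi$, because $\F\geq e^{-2cn}$ and $c\leq\eta$. By
Proposition \ref{key}A, $D(\xi_R\|\pi)\leq4\eta n$. Proposition \ref{key}B and (\ref{chain}) give
$I(R\!:\!B^n)_\xi\geq(1-\eta)\ln M-9\eta n$.

\smallskip
\emph{Private codes.} Take $\psi$ and $\Lambda$ from (\ref{cl}). Choose a state $\sigma$ of $Z^n$
for which the average in the definition of $\sqrt{\F}$ exceeds the right hand side of
(\ref{main}). Let $v$ be its purification in $Z^nZ'$. By Lemma \ref{uhl} there are contractions
$w_m$ from $Z'$ to $B^nK'$ such that
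$$
\langle w_mv|\sqrt{\Lambda_m}V_n\psi_m\rangle
=\sqrt{F\bigl(\mathrm{Tr}_{B^n}\Lambda_mV_n\rho_mV_n^*,\,\sigma\bigr)}.
$$
Consider the contraction
$$
W=\frac1{\sqrt M}\sum_m|m\rangle_R|m\rangle_{R'}\otimes\sqrt{\Lambda_m}\,w_m
$$
from $Z'$ to $RB^nK$, and put $\tau=Wv$.\footnote{The operator $WW^*$ is a version of the privacy
test used in \cite{WTB}.} Then $\langle\tau|V_n\psi\rangle$ equals the above average, and $R$ is
again classical in the state $\chi_{RA^n}$.

We have $\tau=\sqrt\Lambda\,\tau'$ with $\|\tau'\|\leq1$, so
$[f_\pi^{B^n}(\tau)]^2\leq M^{-1}$ as before. Next, $\mathrm{Tr}_RWW^*$ is block diagonal in $R'$
and does not exceed $I/M$. So if $u_{RB^nK}\leq\pi\otimes\sigma'$ for a state $\sigma'$, then
$$
|\langle u|\tau\rangle|^2\leq\|W^*u\|^2\leq\Tr WW^*(\pi\otimes\sigma')\leq M^{-2}.
$$
Thus $[f_\pi^{B^nK}(\tau)]^2\leq M^{-2}$. Applying Proposition \ref{key}B twice to the same
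vector $\xi$, we obtain
\begin{align*}
\ln M-H(R|B^n)_\xi&\geq(1-\eta)\ln M-5\eta n,\\
\ln M-H(R|B^nK)_\xi&\geq2(1-\eta)\ln M-5\eta n .
\end{align*}
By purity of $\xi$, $-H(R|B^nK)=H(R|Z^n)$. Since $\I_{\mathrm p}=H(R|Z^n)-H(R|B^n)$, the sum of
these two inequalities is (\ref{goal}).
\end{proof}

Condition (\ref{gibbs}) is exactly the one under which Theorem \ref{sc} holds for all channels.

\begin{proposition}\label{nec}
Let $G$ be any positive operator whose spectrum contains $0$, and let $\Tr e^{-sG}=+\infty$ for
some $s>0$. Let $\Phi$ be the erasure channel with erasure probability $1/2$, and let $E>0$. Then
$C_{\mathrm q}(E)=0$, but for infinitely many $n$ there are quantum codes of size at least
$e^{snE/4}$ with $\F\geq1/2$ and $\Tr P_n^E\bar\rho=1$.
\end{proposition}

\begin{proof}
The channel coincides with its complementary channel. Since $H(R|B^n)+H(R|Z^n)\geq0$, we have
$\I_{\mathrm q}\leq0$.

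Let $d_n\leq+\infty$ be the rank of the spectral projector of $G$ on $[0,nE/2]$. As
$\Tr e^{-sG}\leq\sum_{n\geq1}d_ne^{-s(n-1)E/2}$, we have $d_n\geq e^{snE/4}$ for infinitely many
$n$. For such $n$, send half of a maximally entangled state through the first channel use, inside
this spectral subspace. In the other uses send a vector from the spectral subspace of $[0,E/2]$.
The first input is not erased with probability $1/2$.
\end{proof}

\section{The reverse Shannon theorem}

Let $\H_n$ be the range of $P_n^E$, a finite-dimensional space. We first show that on $\H_n$ the
isometry $V_n$ is close to an operator in which the whole output $B^n$ is prepared in advance.

\begin{proposition}\label{fact}
For every $r>C_{\ea}(E)$ there is $c>0$ with the following property. For all large $n$ there
exist a unit vector $\varsigma$ of a system $B^nA'$ and an operator
$W:\H_n\otimes\H_{A'}\to\H_Z^{\otimes n}$, $\|W\|^2\leq e^{nr}$, such that the operator
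$$
U\varphi=(I_{B^n}\otimes W)(\varphi\otimes\varsigma),\qquad\varphi\in\H_n,
$$
satisfies $\|U-V_n|_{\H_n}\|\leq e^{-cn}$.
\end{proposition}

\begin{proof}
Choose $E'>E$ and $\eta\in(0,1)$ such that $(1-\eta)r-7\eta>C_{\ea}(E')$. Take $c$ and
$n\geq n_0$ from Proposition \ref{key}, and put $\lambda=e^{nr}$.

Let $\H_R$ be a copy of $\H_n$, and let $\Omega=\sum_k|k\rangle|k\rangle$ for an orthonormal
basis of $\H_n$. Identify an operator $U:\H_n\to\H_{BZ}^{\otimes n}$ with the vector
$(I_R\otimes U)\Omega$. The operator norm is equivalent to the norm of this vector. Its dual norm
is the sum of the Schmidt coefficients across $R:B^nZ^n$.

Let $\U$ be the set of vectors $u$ such that $u_{RB^n}\leq I_R\otimes\sigma$ for some state
$\sigma$. It is convex and invariant under multiplication by phases. Let $\mathcal B$ be the open
ball of radius $e^{-cn}$ in the operator norm. We claim that
\begin{equation}\label{claim}
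V_n\Omega\in\sqrt\lambda\,\U+\mathcal B .
\end{equation}
Suppose not. The set on the right is open and convex. So there is a vector
$y=\sum_jp_j\,e_j\otimes g_j$, written in Schmidt form with $p_j>0$ and $\sum_jp_j=1$, such that
\begin{equation}\label{sep}
\mathrm{Re}\,\langle y|V_n\Omega\rangle\geq
\sqrt\lambda\,\sup_{u\in\U}|\langle y|u\rangle|+e^{-cn}.
\end{equation}
Put
$$
\omega=\sum_jp_j|e_j\rangle\langle e_j|,\qquad
\tau=\sum_j\sqrt{p_j}\,e_j\otimes g_j,\qquad\psi=\sqrt\omega\,\Omega .
$$
Then $\tau$ and $\psi$ are unit vectors, $\tau_R=\omega$ and $y=\sqrt\omega\,\tau$. Hence
$\langle y|V_n\Omega\rangle=\langle\tau|V_n\psi\rangle$. Since $P_n^E\psi=\psi$, (\ref{sep})
implies (\ref{overlap}), with trivial $K$.

Every $u\in\U_\omega^{B^n}$ can be written as $\sqrt\omega\,u'$ with $u'\in\U$, and then
$\langle\tau|u\rangle=\langle y|u'\rangle$. The left hand side of (\ref{sep}) is at most $1$, so
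$[f_\omega^{B^n}(\tau)]^2\leq1/\lambda$. Proposition \ref{key} now gives an input of mean energy
at most $nE'$ with $D(\xi_R\|\omega)\leq2\eta n$. By part B of that proposition and
(\ref{chain}),
$$
I(R\!:\!B^n)_\xi\geq(1-\eta)nr-7\eta n>nC_{\ea}(E').
$$
This contradicts (\ref{cap}) and proves (\ref{claim}).

So there are an operator $U$ with $\|U-V_n|_{\H_n}\|\leq e^{-cn}$ and a state $\sigma$ such that
$(U\Omega)_{RB^n}\leq\lambda I_R\otimes\sigma$. Let $\varsigma$ be a purification of $\sigma$.
The operator $\lambda I_R\otimes\sigma$ is the marginal of
$\sqrt\lambda\,\Omega\otimes\varsigma$. By Lemma \ref{uhl},
$U\Omega=\sqrt\lambda\,w(\Omega\otimes\varsigma)$ for a contraction
$w:\H_n\otimes\H_{A'}\to\H_Z^{\otimes n}$. Take $W=\sqrt\lambda\,w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sc} for $x=\ea$]
Apply Proposition \ref{fact} with a rate $r_1\in(C_{\ea}(E),r)$. Let $\psi_m$ be a purification
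of $\rho_m$, and let $\rho_{B'}$ be the common marginal. The marginal of $UP_n^E\psi_m$ on
$B^nB'$ is at most $e^{nr_1}\varsigma_{B^n}\otimes\rho_{B'}$, which does not depend on $m$. Hence
$$
\frac1M\sum_m\|\sqrt{\Lambda_m}\,UP_n^E\psi_m\|^2\leq e^{nr_1}/M\leq e^{-n(r-r_1)}.
$$
Write $V_n=UP_n^E+(V_n-U)P_n^E+V_n(I-P_n^E)$. The triangle inequality gives
$$
\sqrt{\F}\leq e^{-n(r-r_1)/2}+e^{-cn}+\sqrt{1-\Tr P_n^E\bar\rho}\,,
$$
which is (\ref{main}) with a smaller constant $c$.
\end{proof}

A \emph{simulation protocol with $N$ messages} has the following form. The sender and the
receiver share an arbitrary state. The sender applies an instrument with $N$ outcomes to $A^n$
and her share, and communicates the outcome. The receiver applies to his share a channel that
depends on the outcome. The result is a channel $\Psi_n$ from $A^n$ to $B^n$. For a state $\rho$
of $A^n$ and any reference system, put
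$$
F_n(\rho)=F\bigl(\Psi_n\otimes\id(\rho),\,\Phi^{\otimes n}\otimes\id(\rho)\bigr).
$$

\begin{theorem}\label{rst}
Let $\Phi$ be any channel, let $G$ satisfy (\ref{gibbs}), and let $E>0$.

{\rm A)} For every $r>C_{\ea}(E)$ there is $c>0$ such that, for all large $n$, some protocol with
at most $e^{nr}$ messages satisfies
$$
\sqrt{F_n(\rho)}\geq\Tr P_n^E\rho_{A^n}-e^{-cn}\quad\text{for all states }\rho .
$$

{\rm B)} For every $r<C_{\ea}(E)$ there are states $\rho^{(n)}$ with
$\Tr P_n^E\rho^{(n)}_{A^n}=1$ such that $F_n(\rho^{(n)})\to0$ for every sequence of protocols
with at most $e^{nr}$ messages.
\end{theorem}

The protocol in part A is an explicit version of the convex split construction of Anshu,
Devabathini and Jain \cite{ADJ}. Minimax arguments, of which the separation in Proposition
\ref{fact} is a variant, were used for finite-dimensional channel simulation in \cite{CJT}.

\begin{proof}
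A) Apply Proposition \ref{fact} with a rate $r_1\in(C_{\ea}(E),r)$. Put $\lambda=e^{nr_1}$,
$\epsilon=e^{-cn}$ and $N=\lfloor e^{nr}\rfloor$. The parties share $N$ copies of $\varsigma$,
the sender holding the systems $A'_1,\dots,A'_N$. Let $W_j$ be the operator $W$ acting on $\H_n$
and $A'_j$. Consider the operator
$$
\widetilde W:\;\varphi\;\mapsto\;\frac1{\sqrt N}\bigoplus_{j=1}^NW_j\varphi,\qquad
\Xi=\widetilde W^*\widetilde W=\frac1N\sum_{j=1}^NW_j^*W_j,
$$
defined on $\H_n\otimes\H_{A'}^{\otimes N}$. Add one more summand $\H_0$ to its target space. By
the polar decomposition there is an isometry $W'$, defined on
$\H_A^{\otimes n}\otimes\H_{A'}^{\otimes N}$, such that $W'\sqrt\Xi=\widetilde W$ and such that
$W'$ maps $\H_n^\perp\otimes\H_{A'}^{\otimes N}$ into $\H_0$. The sender applies $W'$, measures
the number $j$ of the summand and communicates it (she sends $1$ if $j=0$). The receiver outputs
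the corresponding copy of $B^n$.

Let $\psi$ be a purification of $\rho$. Put $\psi_0=P_n^E\psi$ and
$\varphi=\psi_0\otimes\varsigma^{\otimes N}$. Since
$\langle\varsigma|W^*W|\varsigma\rangle=U^*U$, we have
$$
W_j^*W_j\varphi=(U^*U\psi_0)\otimes\varsigma^{\otimes N}+z_j .
$$
Here $z_j$ is orthogonal to $\varsigma$ in the $j$-th copy and equal to $\varsigma$ in all the
other copies. So the vectors $z_j$ are mutually orthogonal, and
$\|z_j\|\leq\|W\|\|U\psi_0\|\leq2\sqrt\lambda$. Also $\|U^*U-I\|\leq3\epsilon$. Therefore
\begin{equation}\label{cheb}
\|W'\varphi-\widetilde W\varphi\|=\|(I-\sqrt\Xi)\varphi\|\leq\|(I-\Xi)\varphi\|
\leq3\epsilon+2\sqrt{\lambda/N}.
\end{equation}

We obtain a Stinespring isometry $V'$ of $\Psi_n$ by placing in the environment the number $j$,
the sender's systems and the receiver's unused copies. The receiver's choice of a copy turns
$\widetilde W\varphi$ into $U\psi_0\otimes\theta$, where
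$\theta=N^{-1/2}\sum_{j=1}^N|j\rangle\otimes\varsigma^{\otimes(N-1)}$ is a unit vector. The
vector $V'(\psi-\psi_0)$ lies in the branch $j=0$, so it is orthogonal to
$V_n\psi\otimes\theta$. By (\ref{cheb}),
$$
|\langle V_n\psi\otimes\theta|V'\psi\rangle|\geq\|\psi_0\|^2-4\epsilon-2\sqrt{\lambda/N}.
$$
The left hand side is at most $\sqrt{F_n(\rho)}$ by Lemma \ref{uhl}. The error terms are
exponentially small, uniformly in $\rho$.

B) Let $r<r_1<C_{\ea}(E)$, and take entanglement-assisted codes of size $M\geq e^{nr_1}$ from
Lemma \ref{direct}. Put $\rho^{(n)}=M^{-1}\sum_m|m\rangle\langle m|\otimes\rho_m$. The test
$\sum_m|m\rangle\langle m|\otimes\Lambda_m$ accepts the output of $\Phi^{\otimes n}$ with
probability tending to $1$.

In a simulation protocol, the unnormalized state of $B'$ and the receiver's share for a given
outcome does not exceed their initial state, which does not depend on $m$. So all the states
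$\Psi_n\otimes\id(\rho_m)$ are bounded above by a single operator of trace $N$. The test
therefore accepts the output of $\Psi_n$ with probability at most $N/M\to0$. Monotonicity of the
fidelity completes the proof.
\end{proof}

\begin{remark}
In the protocol of part A the system $Z^n$ is produced in the sender's laboratory. So the
protocol simulates the isometry $V_n$ itself, with the environment returned to the sender.
\end{remark}

\section{The mean energy constraint}

Under the constraint $\Tr G_n\bar\rho\leq nE$ the optimal rate depends on the permitted error.
For the classical Gaussian channel this dependence is known \cite{YCDP}. For classical
communication over the pure-loss channel, Wilde and Winter \cite{WW} gave the coding scheme used
below. Theorems \ref{sc} and \ref{rst} determine the dependence in general.

We measure the error of simulation by the energy-constrained Bures distance considered in
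\cite{Sh},
$$
\beta_{nE}^{G_n}(\Psi_n,\Phi^{\otimes n})=
\sup\Bigl\{\sqrt{2-2\sqrt{F_n(\rho)}}\;\Big|\;\Tr G_n\rho_{A^n}\leq nE\Bigr\}.
$$

\begin{theorem}\label{mean}
Let $\Phi$ be any channel, let $G$ satisfy (\ref{gibbs}), and let $E>0$ and
$\varepsilon\in(0,1)$.

{\rm A)} For each of the four tasks, the supremum of the rates $r$ for which there are codes of
size at least $e^{nr}$ with $\Tr G_n\bar\rho\leq nE$ and $\liminf_n\F\geq1-\varepsilon$ equals
$$
C_x\bigl(E/(1-\varepsilon)\bigr).
$$

{\rm B)} The infimum of the rates $r$ for which there are simulation protocols with at most
$e^{nr}$ messages and $\limsup_n[\beta_{nE}^{G_n}(\Psi_n,\Phi^{\otimes n})]^2\leq2\varepsilon$
equals
$$
C_{\ea}(E/\varepsilon).
$$
\end{theorem}

\begin{proof}
A) Let $r<C_x(E/(1-\varepsilon))$. With probability $1-\varepsilon$ use the codes of Lemma
\ref{direct} at energy $E/(1-\varepsilon)$, and otherwise send a ground state. The mean energy is
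at most $nE$. The fidelity is at least $1-\varepsilon$ times that of the original code. For
$x=\mathrm p$ this follows from the monotonicity of $F(\rho,\sigma)$ in $\rho$, and for the other
tasks from linearity.

Let $r>C_x(E/(1-\varepsilon))$. By continuity, $r>C_x(E')$ for some $E'>E/(1-\varepsilon)$.
Markov's inequality gives $1-\Tr P_n^{E'}\bar\rho\leq E/E'$. By Theorem \ref{sc},
$\limsup_n\F\leq E/E'<1-\varepsilon$.

B) Let $r>C_{\ea}(E/\varepsilon)$. Every admissible input satisfies
$\Tr P_n^{E/\varepsilon}\rho_{A^n}\geq1-\varepsilon$. So the protocols of Theorem \ref{rst}A at
energy $E/\varepsilon$ have the required accuracy.

Let $r<C_{\ea}(E/\varepsilon)$. By continuity, $r<C_{\ea}(E/\varepsilon')$ for some
$\varepsilon'\in(\varepsilon,1)$. With probability $\varepsilon'$ use the state $\rho^{(n)}$ of
Theorem \ref{rst}B at energy $E/\varepsilon'$, and otherwise a ground state. Record the choice in
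the reference system. This input has mean energy at most $nE$, and
$\sqrt{F_n}\leq1-\varepsilon'+o(1)$ for it. So the squared distance is at least
$2\varepsilon'-o(1)$.
\end{proof}

\begin{remark}
Letting $\varepsilon\to0$ in part A shows that (\ref{cap}) is the capacity with vanishing error
under the mean energy constraint, with no assumption on the output entropy. By part B, simulation
with vanishing error under this constraint requires a rate of at least $\sup_{E'}C_{\ea}(E')$,
which may be infinite.
\end{remark}

\medskip
\textbf{Example: the pure-loss channel.}
Let $G$ be the number operator of one mode, and let $\Phi$ have transmissivity
$\kappa\in(1/2,1)$. With $g(t)=(t+1)\ln(t+1)-t\ln t$, the capacities are \cite{WQ,Hol}
\begin{gather*}
C_{\mathrm q}(E)=C_{\mathrm p}(E)=g(\kappa E)-g((1-\kappa)E),\\
C_{\ea}(E)=g(E)+g(\kappa E)-g((1-\kappa)E).
\end{gather*}
For quantum communication with at most $nE$ photons, the strong converse bounds provided by
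\cite{WW}, \cite{Wil} and \cite{Pir} are, respectively,
$$
g(\kappa E),\qquad\ln\frac{\kappa}{1-\kappa},\qquad g(E)-g((1-\kappa)E).
$$
Each of them is strictly larger than $C_{\mathrm q}(E)$. Theorem \ref{sc} shows that the fidelity
decays exponentially at every rate above $C_{\mathrm q}(E)$ itself, for both quantum and private
codes. Theorem \ref{rst} shows that on inputs with at most $nE$ photons the channel can be
simulated at any rate above $C_{\ea}(E)$. If only the mean photon number is bounded, Theorem
\ref{mean} gives the optimal quantum and private rate at fidelity $1-\varepsilon$ as
$$
g\Bigl(\frac{\kappa E}{1-\varepsilon}\Bigr)-g\Bigl(\frac{(1-\kappa)E}{1-\varepsilon}\Bigr).
$$

The three theorems apply equally to thermal attenuators, amplifiers and non-Gaussian channels,
including those whose capacities have no known closed form. They do not give the optimal
exponents, and they do not cover adaptive protocols with two-way classical communication.

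\begin{thebibliography}{99}

\bibitem{ADJ} A.~Anshu, V.K.~Devabathini, R.~Jain, ``Quantum communication using coherent
rejection sampling'', Phys. Rev. Lett. 119, 120506 (2017).

\bibitem{BGWW} B.R.~Bardhan, R.~Garc\'ia-Patr\'on, M.M.~Wilde, A.~Winter, ``Strong converse for
the classical capacity of optical quantum communication channels'', IEEE Trans. Inf. Theory 61,
1842 (2015).

\bibitem{BT} S.~Beigi, M.~Tomamichel, preprint on the strong converse for the quantum capacity
via a fully quantum blowing-up lemma (2026).

\bibitem{BDHSW} C.H.~Bennett, I.~Devetak, A.W.~Harrow, P.W.~Shor, A.~Winter, ``The quantum reverse
Shannon theorem and resource tradeoffs for simulating quantum channels'', IEEE Trans. Inf. Theory
60, 2926 (2014).

\bibitem{BCR} M.~Berta, M.~Christandl, R.~Renner, ``The quantum reverse Shannon theorem based on
one-shot information theory'', Commun. Math. Phys. 306, 579 (2011).

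\bibitem{BCWZ} H.~Buhrman, R.~Cleve, R.~de~Wolf, C.~Zalka, ``Bounds for small-error and
zero-error quantum algorithms'', Proc. 40th FOCS, 358 (1999).

\bibitem{CJT} M.X.~Cao, R.~Jain, M.~Tomamichel, ``Quantum channel simulation in fidelity is no
more difficult than state splitting'', Proc. IEEE ISIT (2024).

\bibitem{CT} H.-C.~Cheng, M.~Tomamichel, preprint on exponential strong converses for
finite-dimensional channels (2026); reference [CT26] in \cite{Wil}.

\bibitem{GW} M.K.~Gupta, M.M.~Wilde, ``Multiplicativity of completely bounded $p$-norms implies a
strong converse for entanglement-assisted capacity'', Commun. Math. Phys. 334, 867 (2015).

\bibitem{Hol} A.S.~Holevo, ``Entanglement-assisted capacities of constrained quantum channels'',
Theory Probab. Appl. 48, 243 (2004).

\bibitem{HS} A.S.~Holevo, M.E.~Shirokov, ``On classical capacities of infinite-dimensional
quantum channels'', Probl. Inf. Transm. 49, 15 (2013).

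\bibitem{KBK} T.V.~Kondra et al., preprint on exponential strong converses for degradable and
antidegradable channels (2026); reference [KBK$^+$26] in \cite{Wil}.

\bibitem{Pir} S.~Pirandola, ``Energy-constrained two-way capacities of pure-loss and
quantum-limited amplifier channels'', arXiv:2610.06832.

\bibitem{Sh} M.E.~Shirokov, ``Operator \emph{E}-norms and their use'', arXiv:1806.05668.

\bibitem{Wil} M.M.~Wilde, ``Strong converse for the quantum capacity of the pure-loss bosonic
channel'', arXiv:2609.16608.

\bibitem{WQ} M.M.~Wilde, H.~Qi, ``Energy-constrained private and quantum capacities of quantum
channels'', IEEE Trans. Inf. Theory 64, 7802 (2018).

\bibitem{WTB} M.M.~Wilde, M.~Tomamichel, M.~Berta, ``Converse bounds for private communication
over quantum channels'', IEEE Trans. Inf. Theory 63, 1792 (2017).

\bibitem{WW} M.M.~Wilde, A.~Winter, ``Strong converse for the classical capacity of the pure-loss
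bosonic channel'', Probl. Inf. Transm. 50, 117 (2014).

\bibitem{Win} A.~Winter, ``Tight uniform continuity bounds for quantum entropies: conditional
entropy, relative entropy distance and energy constraints'', Commun. Math. Phys. 347, 291 (2016).

\bibitem{YCDP} W.~Yang, G.~Caire, G.~Durisi, Y.~Polyanskiy, ``Optimum power control at finite
blocklength'', IEEE Trans. Inf. Theory 61, 4598 (2015).

\end{thebibliography}

\end{document}
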